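\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}_N}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\mathfrak{r}}

\title[Endpoint convergence for the periodic Schr\"odinger equation]{The endpoint of Carleson's problem for the periodic Schr\"odinger equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $d\ge2$ the solutions to the Schr\"odinger equation on $\T^d$ converge almost everywhere to their initial datum whenever it belongs to $H^{d/(d+2)}(\T^d)$. More generally, for every $\alpha\in(0,d]$ we obtain convergence outside a set of zero $\alpha$-Hausdorff measure at the regularity
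\[ s=\frac{d}{2(d+2)}(d+2-\alpha). \]
Convergence is known to fail for every smaller $s$, so this completes the solution of Carleson's problem on $\T^d$, and of its fractal refinement, in all dimensions $d\ge2$. The proof combines a level set estimate with no derivative loss and a power gain in the critical decoupling inequality, which comes from the discretized projection theorem.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Sobolev regularity of $f$ that is needed for $e^{it\Delta}f(x)$ to tend to $f(x)$ at almost every point as $t\to0$. On the real line the answer is $s\ge1/4$, by the works of Carleson \cite{Ca} and of Dahlberg and Kenig \cite{DK}. On $\R^d$ with $d\ge2$, convergence fails for $s<\frac d{2(d+1)}$ by Bourgain \cite{B16}, and it holds for $s>\frac d{2(d+1)}$ by Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ}. The Euclidean endpoint has recently been announced in \cite{OA}.

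On the torus $\T^d$, the condition $s>\frac d{d+2}$ was shown to be sufficient in \cite{MV,WZ,CLS}, as a consequence of the Strichartz estimates of \cite{B93,BD}. Following \cite{SS,BBCR}, one may ask more precisely for convergence $\alpha$-almost everywhere, meaning outside a set of zero $\alpha$-Hausdorff measure. Eceizabarrena and Luc\`a \cite{EL} proved that this holds on $\T^d$ when $s>s_\alpha$, where
\[ s_\alpha=\frac{d}{2(d+2)}(d+2-\alpha), \]
and they conjectured that a smaller exponent suffices. For $d\ge2$ this turned out to be false. Cen, Gao and Zhang \cite{CGZ} and Gottlieb Fenves and Tan \cite{GFT} found data that diverge on sets of positive measure for every $s<\frac d{d+2}$, and \cite{GFT} also contains divergence sets of dimension at least $\alpha$ for every $s<s_\alpha$. The case $s=s_\alpha$ was left open. For data with frequencies of size $N$ in $d=2$, a maximal estimate with a logarithmic loss is given in \cite{CGZ}.

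We prove that convergence holds at the endpoint. We normalize space and time so that $\T=\R/\Z$ and the partial sums of the solution are
\[ S_n(t)f(x)=\sum_{|k|_\infty\le n}\widehat f(k)\,e(k\cdot x+|k|^2t),\qquad e(y)=e^{2\pi iy}. \]
As in \cite{EL}, $e^{it\Delta}f(x)$ is the limit of $S_n(t)f(x)$, and $f(x)$ is this limit at $t=0$.

\begin{theorem}\label{MainThm}
Let $d\ge2$, $0<\alpha\le d$ and $f\in H^{s_\alpha}(\T^d)$. For $\alpha$-almost every $x\in\T^d$, the sums $S_n(t)f(x)$ converge uniformly in $t\in\R$. In particular,
\begin{equation}\label{Conv}
\lim_{t\to0}e^{it\Delta}f(x)=f(x)\qquad\alpha\text{-almost everywhere}.
\end{equation}
\end{theorem}

\begin{remark}
Together with the counterexamples above, applied with a slightly larger $\alpha$ when $\alpha<d$, the theorem shows that for $d\ge2$ the property \eqref{Conv} holds for all $f\in H^s(\T^d)$ \emph{if and only if} $s\ge s_\alpha$. For Lebesgue measure the condition is $s\ge\frac d{d+2}$. We do not address the case $d=1$.
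\end{remark}

Theorem~\ref{MainThm} follows from a maximal estimate for the following measures.

\begin{definition}
A positive Borel measure $\mu$ on $\T^d$ is $\alpha$-dimensional if $c_\alpha(\mu)=\sup_{x,r}r^{-\alpha}\mu(B(x,r))$ is finite.
\end{definition}

\begin{theorem}\label{MaxThm}
Let $d\ge2$, $0<\alpha\le d$ and $2\le q<\frac{2(d+2)}d$. Then
\begin{equation}\label{MaxEst}
\Big\|\sup_{t\in\R}\,\sup_{n}|S_n(t)f|\Big\|_{L^q(\T^d,d\mu)}\lesssim c_\alpha(\mu)^{1/q}\,\|f\|_{H^{s_\alpha}(\T^d)}
\end{equation}
for every $\alpha$-dimensional measure $\mu$.
\end{theorem}

The Dirichlet kernel and the measure $|x|^{\alpha-d}dx$ show that \eqref{MaxEst} fails for $q>\frac{2(d+2)}d$.

There are two difficulties. The first is that the critical Strichartz estimate is false without a loss, even for a single frequency scale $N$. We show that its weak-type version holds with no loss at all heights $\lambda\ge N^\delta$. To do so we restrict the solution to the cosets of $\ell^{-1}\Z^{d+1}$ for a prime $\ell$, use Gauss sums as in the finite field Stein--Tomas argument \cite{MT}, and average over $\ell$. Averages over prime denominators were used in this context in \cite{HL}. In $d=1$, a weak-type estimate at all heights is due to Deng, Fan, Guo, Guo and Luo \cite{DFGGL}, and in $d=2$ the sharp logarithmic loss in the strong estimate is due to Herr and Kwak \cite{HK}.

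The second and main difficulty is that the frequency scales have to be summed in $\ell^2$ rather than in $\ell^1$. We show that the sets of space-time on which different scales are nearly extremal cannot be nested. Where such a set is sparse, this follows from dispersion and from a velocity averaging argument in the spirit of \cite{GLPS,GMW}. Where it has positive dimension over a range of scales, we prove that the decoupling inequality improves by a power. The reason is that otherwise the ball inflation step of Bourgain and Demeter \cite{BD} would be sharp at many scales, which contradicts the projection theorem of Bourgain \cite{B10} and He \cite{He}.

Section~\ref{SecPrelim} contains notation, the results that we quote and two local estimates. In Section~\ref{SecProof} we deduce both theorems from three estimates at a fixed frequency scale. The first is proved in Section~\ref{SecLevel}. The second is proved in Section~\ref{SecGain}, using the improved decoupling of Section~\ref{SecDec}. The third is a major arc computation, which we leave for Appendix~\ref{App}.

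\section{Preliminaries}\label{SecPrelim}

Throughout, $d\ge2$ and
\[ p=\frac{2(d+2)}d,\qquad \gamma=1-\frac2p=\frac2{d+2},\qquad\text{so that}\quad s_\alpha=\frac d2-\frac\alpha p. \]
Estimates that contain $\eps$ hold for every $\eps>0$, with a constant depending on $\eps$.

A \emph{scale} is a number $4^j$ with $j\ge0$. An \emph{$r$-cube} is a half-open dyadic cube of side $r$ in $\R^d\times\R$. A \emph{graph} is a union of $1$-cubes, no two of which have the same spatial projection. An \emph{$r$-slab} is the $r$-neighborhood of an affine hyperplane of $\R^d$. We fix an even $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. We also fix a Schwartz function $\psi$ on $\R^{d+1}$ with $|\psi|\ge1$ on $[0,1]^{d+1}$ and with Fourier support in $B(0,1/4)$, and we write $\psi_B$ for its translate and dilate adapted to a cube $B$.

Given a scale $N$ and coefficients $a=(a_k)$ supported in $\Z^d\cap[-N,N)^d$, let
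\begin{equation}\label{DefU}
u(x,t)=\sum_ka_k\,e(k\cdot x+|k|^2t),\qquad U(x,t)=N^{-d/2}\,u(x/N,t/N^2).
\end{equation}
The function $U$ is defined on $\X=(\R/N\Z)^d\times\R/N^2\Z$. We identify a set $E\subset\X$ with a periodic subset of $\R^{d+1}$, and $|E|$ is the measure of one period. For a scale $\rho\le N^2$, we let $E(\rho)$ be the union of the $\rho$-cubes that meet $E$, which is again periodic. The Strichartz estimate of \cite{BD} reads
\begin{equation}\label{Str}
\|u\|_{L^p(\T^{d+1})}=\|U\|_{L^p(\X)}\lesssim N^\eps\|a\|_2 .
\end{equation}

For a scale $\rho$, split $[-1,1)^d$ into dyadic cubes $\tau$ of side $\rho^{-1/2}$, which we call caps. A \emph{$\rho$-family} is a function $v=\sum_\tau v_\tau$, together with its pieces $v_\tau\in L^2(\R^{d+1})$, such that $\widehat{v_\tau}$ is supported within distance $1/\rho$ of $\{(\xi,|\xi|^2):\xi\in\tau\}$. We write
\[ \|v\|_{q,\rho}=\Big(\sum_\tau\|v_\tau\|_{L^q(\R^{d+1})}^2\Big)^{1/2}. \]
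If $\rho'<\rho$, grouping the pieces turns $v$ into a $\rho'$-family, and $\psi_bv$ is a $\rho'$-family for every $\rho'$-cube $b$. Likewise $\psi_BU$ is a $\rho$-family for every $\rho$-cube $B$. Its pieces are $\psi_BU_\tau$, where $U_\tau$ contains the terms with $k/N\in\tau$. The decoupling theorem \cite{BD} and Bernstein's inequality give
\begin{equation}\label{Dec}
\|v\|_p+\|v\|_{p,\rho'}\lesssim\rho^\eps\|v\|_{p,\rho},\qquad\qquad \|v\|_{p,\rho}\lesssim\rho^{-1/2}\|v\|_{2,\rho}.
\end{equation}

We need three more known results. The first is the estimate of Du and Zhang \cite{DZ}: if $X$ is a graph inside a $\rho$-cube and $\widehat g$ is supported in a fixed ball of $\R^d$, then the Euclidean solution satisfies
\begin{equation}\label{DuZhang}
\|e^{it\Delta}g\|_{L^2(X)}\lesssim\rho^{\frac d{2(d+1)}+\eps}\|g\|_2 .
\end{equation}
The second is the multilinear Kakeya inequality \cite{G10,CV}: for a finite collection $\mathcal T$ of tubes $T\subset\R^{d+1}$ of unit width and with unit directions $e_T$,
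\begin{equation}\label{Kakeya}
\int\Big(\sum_{T_0,\dots,T_d\in\mathcal T}|e_{T_0}\wedge\dots\wedge e_{T_d}|\,1_{T_0}\cdots1_{T_d}\Big)^{1/d}\lesssim(\#\mathcal T)^{\frac{d+1}d}.
\end{equation}
The third is the case of hyperplanes in \cite[Theorem 1]{He}. We write $\mathcal N_\delta$ for the $\delta$-covering number and $\pi_e$ for the orthogonal projection onto $e^\perp$.

\begin{theorem}[He]\label{HeThm}
Given $0<\beta<d+1$ and $\kappa>0$, there is $\eps_0>0$ such that the following holds for small $\delta>0$. Let $A$ be a subset of the unit ball of $\R^{d+1}$ with $\mathcal N_\delta(A)\ge\delta^{-\beta+\eps_0}$, and let $m$ be a probability measure on $\mathbb S^d$. Suppose that for all $r\ge\delta$, $z\in\R^{d+1}$ and $e'\in\mathbb S^d$,
\[ \mathcal N_\delta(A\cap B(z,r))\le\delta^{-\eps_0}r^\kappa\mathcal N_\delta(A),\qquad m\{e:|e\cdot e'|\le r\}\le\delta^{-\eps_0}r^\kappa. \]
Then, for all $e$ outside a set of $m$-measure at most $\delta^{\eps_0}$, every $A'\subset A$ with $\mathcal N_\delta(A')\ge\delta^{\eps_0}\mathcal N_\delta(A)$ satisfies $\mathcal N_\delta(\pi_eA')\ge\delta^{-\frac{d\beta}{d+1}-\eps_0}$.
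\end{theorem}

We close the section with two local estimates. In their proofs, $P_\tau$ is a smooth Fourier multiplier equal to $1$ on the support allowed for $\widehat{v_\tau}$ and adapted to a box of dimensions $\simeq\rho^{-1/2}\times\dots\times\rho^{-1/2}\times\rho^{-1}$. The first estimate uses decoupling in one dimension less, as in the narrow estimates of \cite{G18,DZ}.

\begin{lemma}\label{Narrow}
There is $c_0=c_0(d)\in(0,1)$ such that the following holds. Let $X$ be a graph, let $\rho^{-1/2}\le r\le1$, and let $v$ be a $\rho$-family such that all caps with $v_\tau\ne0$ meet a given $r$-slab. Then $\|v\|_{L^p(X)}\lesssim\rho^\eps r^{c_0}\|v\|_{p,\rho}$.
\end{lemma}

\begin{proof}
By grouping the pieces and using \eqref{Dec}, we may assume that $r\simeq\rho^{-1/2}$. For a $\rho$-cube $B$, foliate the Fourier support of $\psi_Bv$ by vertical translates of the paraboloid. Then \eqref{DuZhang} and the Cauchy--Schwarz inequality bound $\|v\|_{L^2(X\cap B)}$ by a multiple of $\rho^{-\frac1{2(d+1)}+\eps}\|\psi_Bv\|_2$. Summing the squares over $B$,
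\[ \|v\|_{L^2(X)}\lesssim\rho^{-\frac1{2(d+1)}+\eps}\|v\|_{2,\rho}. \]
After a Galilean transformation and a rotation, the slab is $|\xi_d|\le r$. For fixed $x_d$, the function $v$ then has Fourier support within $O(1/\rho)$ of the paraboloid in $\R^d$, and the projections of the caps have bounded overlap. Decoupling for fixed $x_d$ and Minkowski's inequality give
\[ \|v\|_{p_1}\lesssim\rho^\eps\|v\|_{p_1,\rho},\qquad p_1=\tfrac{2(d+1)}{d-1}>p. \]
Both estimates remain true if the Fourier supports are enlarged by a constant factor. Hence we may interpolate them for the operator $(g_\tau)\mapsto1_X\sum_\tau P_\tau g_\tau$.
\end{proof}

For a nonempty union $X$ of $1$-cubes, let
\[ \mathcal A(X)=\sup_{z\in X}\int_X(1+|z-z'|)^{-d/2}\,dz'. \]

\begin{lemma}\label{Disp}
Let $X$ be a union of $1$-cubes inside a $\rho$-cube, and let $m$ be the number of $\rho^{1/2}$-cubes that meet $X$. For every $\rho$-family $v$,
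\[ \|v\|_{L^2(X)}^2\lesssim\mathcal A(X)\,\rho^{-1}\|v\|_2^2\qquad\text{and}\qquad\|v\|_{L^2(X)}^2\lesssim\mathcal A(X)\,\rho^\eps m^\gamma\|v\|_{p,\rho}^2 . \]
\end{lemma}

\begin{proof}
Let $F$ be supported in $X$ with $\|F\|_2=1$, and let $\Sigma$ be the $O(1/\rho)$-neighborhood of a bounded piece of the paraboloid. By stationary phase, a smooth majorant of $1_\Sigma$ has inverse Fourier transform $O(\rho^{-1}(1+|z|)^{-d/2})$. Schur's test gives $\int_\Sigma|\widehat F|^2\lesssim\mathcal A(X)/\rho$, and the first estimate follows by duality.

Up to an error $O(\rho^{-10d})$ in $L^{p'}$, the function $P_\tau F$ is supported in $m$ tubes of volume $\rho^{\frac{d+2}2+\eps}$. By H\"older's inequality,
\[ \sum_\tau\|P_\tau F\|_{p'}^2\lesssim m^\gamma\rho^{1+\eps}\int_\Sigma|\widehat F|^2+\rho^{-d}\lesssim\mathcal A(X)\,\rho^\eps m^\gamma. \]
Since $\langle v,F\rangle=\sum_\tau\langle v_\tau,P_\tau F\rangle$, the second estimate follows.
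\end{proof}

\section{Proof of Theorems \ref{MainThm} and \ref{MaxThm}}\label{SecProof}

We use three estimates for the function $U$ in \eqref{DefU}. In all of them $\|a\|_2\le1$. The first one implies that $\int_E|U|^2\lesssim|E|^\gamma$ for every graph $E\subset\X$.

\begin{proposition}\label{OneScale}
Let $2\le q<p$. If $0\le w\le1$ and $\int_{\X}w\le W$, then
\[ \Big(\int_{\X}|U|^qw\Big)^{1/q}\lesssim W^{\frac1q-\frac1p}\,(1+W/N^d)^\eps . \]
\end{proposition}

The second one improves on this bound when the graph is clustered.

\begin{proposition}\label{Gain}
There is $\eta=\eta(d)>0$ such that the following holds. Let $E\subset\X$ be a graph with $|E|\le M$, and let $L\le R\le N^2$ be scales such that
\begin{equation}\label{Room}
L\le N\qquad\text{and}\qquad MR^{\frac{d+2}2}\le N^{d+2}/L.
\end{equation}
\begin{enumerate}
\item[(i)] If $|E(R)|\lesssim MR^{\frac{d+2}2}$, then $\int_E|U|^2\lesssim L^{-\eta}M^\gamma$.
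\item[(ii)] If $R\le N$ and $E$ meets at most $M/L$ of the $R^{1/2}$-cubes of $\X$, then $\int_E|U|^2\lesssim R^\eps L^{-\eta}M^\gamma$.
\end{enumerate}
\end{proposition}

The third one is not needed when $\alpha=d$.

\begin{lemma}\label{Light}
Let $0<\alpha<\frac{d+2}2$, and let $\sigma>0$ be small enough in terms of $d$ and $\alpha$. If every time slice of $E\subset\X$ has measure at most $N^{\alpha-2+\sigma}$, then $\int_E|U|^2\lesssim N^{\alpha\gamma-\sigma/2}$.
\end{lemma}

Normalize $\mu$ so that every dyadic cube of side $r\le1$ has measure at most $r^\alpha$. Let $t:\T^d\to\T$ be a Borel function, and let $\nu$ be the image of $\mu$ under $x\mapsto(x,t(x))$. Write a trigonometric polynomial as a sum over scales, $f=\sum_Nf_N$, where $f_1$ is the mean of $f$ and $f_N$ has frequencies $N/4\le|k|_\infty<N$. Let $u_N=e^{it\Delta}f_N$ and $c_N=N^{s_\alpha}\|f_N\|_2$. We will prove that
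\begin{equation}\label{Goal}
\Big\|\sum_N|u_N|\Big\|_{L^q(\nu)}\lesssim\Big(\sum_Nc_N^q\Big)^{1/q},\qquad2\le q<p,
\end{equation}
uniformly in the function $t$.

This implies both theorems. The right-hand side is $\lesssim\|f\|_{H^{s_\alpha}}$, so for $q>2$ the Christ--Kiselev maximal inequality \cite{CK} gives $\|\sup_n|S_nf|\|_{L^q(\nu)}\lesssim\|f\|_{H^{s_\alpha}}$. As the function $t$ is arbitrary, \eqref{MaxEst} follows for trigonometric polynomials, and then for all $f\in H^{s_\alpha}$ by monotone convergence. The case $q=2$ follows by H\"older's inequality. Applying \eqref{MaxEst} to $f-S_n(0)f$ and letting $n\to\infty$, we see that the partial sums are uniformly Cauchy in $t$ for $\mu$-almost every $x$. The exceptional set is a Borel set that does not depend on $\mu$, so by Frostman's lemma it has zero $\alpha$-Hausdorff measure.

\subsection*{Decomposition of $\nu$}
An \emph{$N$-box} is the product of a dyadic cube of $\T^d$ of side $N^{-1}$ and a dyadic interval of length $N^{-2}$. The rescaling in \eqref{DefU} turns the $N$-boxes into the $1$-cubes of $\X$, and we use the same name for a set and for its image.

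Fix a dyadic number $\Theta\le1$, and let $E_N$ be the union of the $N$-boxes $Q$ such that
\[ \tfrac12\Theta N^{-\alpha}<\nu(Q)\le\Theta N^{-\alpha}. \]
As $\Theta$ varies, these sets cover $\nu$-almost every point. The set $E_N$ consists of at most $M=2N^\alpha/\Theta$ boxes, and it is a union of at most $2/\Theta$ graphs in $\X$.

Since $U$ has bounded frequencies, on each $1$-cube $Q$ we have
$\sup_Q|U|^q\lesssim\int_Q|U|^q*(1+|\cdot|)^{-d-2}$.
Translates of $U$ are again of the form \eqref{DefU}. Therefore, for every union of $N$-boxes $E\subset E_N$,
\begin{equation}\label{Transfer}
\|u_N\|_{L^q(E,\nu)}\lesssim\Theta^{1/p}\,c_N\,M^{\frac1p-\frac1q}\sup_{\|a\|_2\le1}\|U\|_{L^q(E)}.
\end{equation}
In particular, Proposition~\ref{OneScale} gives
\begin{equation}\label{Base}
\|u_N\|_{L^q(E_N,\nu)}\lesssim\Theta^{\frac1{2p}}c_N,\qquad2\le q<p.
\end{equation}

Fix $0<\sigma\le\min(\alpha\gamma,1)/(2d+6)$. If $\alpha\ge\frac{d+2}2$, set $H_N=E_N$. Otherwise, take $\sigma$ as small as Lemma~\ref{Light} requires, and let $H_N$ be the part of $E_N$ that lies over those time intervals of length $N^{-2}$ which carry more than $N^{\alpha-2+\sigma}$ boxes of $E_N$. In this second case,
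\begin{equation}\label{Times}
\text{the projection of $H_N$ to the time axis $\T$ has measure at most }2\Theta^{-1}N^{-\sigma}.
\end{equation}

For $z\in H_N$, let $\Lambda_N(z)$ be the largest scale $\Lambda\le N^\sigma$ such that $z\in H_\Lambda\cup H_{N/\Lambda}$. It exists because $\Lambda=1$ is admissible. For $z\in E_N\setminus H_N$, let $\Lambda_N(z)=N$. The sets $E_{N,\Lambda}=\{z\in E_N:\Lambda_N(z)=\Lambda\}$ are unions of $N$-boxes, and we claim that
\begin{align}
\sum_N1_{E_{N,\Lambda}}&\lesssim\log(2\Lambda),\label{Overlap}\\
\|u_N\|_{L^q(E_{N,\Lambda},\nu)}&\lesssim(\Theta/\Lambda)^{c}\,c_N\label{Piece}
\end{align}
for some $c=c(d,\alpha,q)>0$. It follows that
\[ \Big\|\sum_N|u_N|1_{E_{N,\Lambda}}\Big\|_{L^q(\nu)}\lesssim\log(2\Lambda)\,(\Theta/\Lambda)^c\Big(\sum_Nc_N^q\Big)^{1/q}, \]
and summing over $\Theta$ and $\Lambda$ gives \eqref{Goal}.

\subsection*{Proof of \eqref{Overlap}}
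Fix $z$. It suffices to count the scales $N>\Lambda$ with $z\in E_{N,\Lambda}$, and for all of these $z\in H_N$. Let $N'<N$ be two of them. Since $\Lambda_N(z)=\Lambda<N'$, we have $N'>N^\sigma$. For the same reason, if $N'\ge N^{1-\sigma}$ then $N/N'\le\Lambda$. By the first property, all these scales lie in $O_\sigma(1)$ intervals of the form $[Y^{1-\sigma},Y]$. By the second, each such interval contains $O(\log(2\Lambda))$ of them.

\subsection*{Proof of \eqref{Piece}}
By \eqref{Base} with a larger exponent and H\"older's inequality, we may take $q=2$. By \eqref{Base} again, we may assume that $\Lambda$ is large and that $\Theta\ge\Lambda^{-\sigma_1}$, where $\sigma_1\in(0,\sigma/2]$ is at our disposal. We will show that
\begin{equation}\label{Piece2}
\int_{E_{N,\Lambda}}|U|^2\lesssim\Theta^{-1}\Lambda^{-\eta_1}M^\gamma
\end{equation}
with $\eta_1>0$ independent of $\sigma_1$. Taking $\sigma_1\le\eta_1/2$ and using \eqref{Transfer}, we then obtain \eqref{Piece}.

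If $\Lambda=N$, then $E_{N,\Lambda}=E_N\setminus H_N$, which is either empty or covered by Lemma~\ref{Light}. Otherwise $\Lambda\le N^\sigma$, and $E_{N,\Lambda}$ is a union of $O(1/\Theta)$ graphs, each contained in $H_{N/\Lambda}$ or in $H_\Lambda$. Let $E$ be one of them, and let $L$ be the largest scale with $L\le\Lambda^{\sigma/2}$. Observe that, as a subset of $\X$, the set $H_{N/D}$ consists of at most $MD^{-\alpha}$ boxes of dimensions $D\times\dots\times D\times D^2$.

Suppose first that $E\subset H_{N/\Lambda}$, and take $R=\Lambda^4\le N$. Then $E$ meets at most $M\Lambda^{-\alpha}\le M/L$ cubes of side $R^{1/2}$. Moreover $LMR^{\frac{d+2}2}\le2N^d\Lambda^{2d+6}\le N^{d+2}$. Thus Proposition~\ref{Gain}(ii) applies.

Suppose now that $E\subset H_\Lambda$, and put $D=N/\Lambda$. Let $R_*$ be the largest scale that satisfies the second condition in \eqref{Room}, so that
\[ MR_*^{\frac{d+2}2}\simeq N^{d+2}/L\qquad\text{and}\qquad N^\gamma\lesssim R_*\le N^{2-\alpha\gamma}\le D^2 . \]
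In particular $L\le\min(R_*,D)$. If $\alpha\ge\frac{d+2}2$, take $R=\min(R_*,D)$. Then $E(R)\subset H_\Lambda$, so
\[ |E(R)|\le MD^{d+2-\alpha}=2\Theta^{-1}\Lambda^{\alpha-d-2}N^{d+2}. \]
The middle expression is at most $MD^{\frac{d+2}2}$ and the last one is $\lesssim N^{d+2}/L$. Hence $|E(R)|\lesssim MR^{\frac{d+2}2}$. If $\alpha<\frac{d+2}2$, take $R=R_*$. Since $R\le D^2$, the time projection of $E(R)$ is contained in that of $H_\Lambda$, and \eqref{Times} gives
\[ |E(R)|\le2\Theta^{-1}\Lambda^{-\sigma}N^{d+2}\lesssim N^{d+2}/L\simeq MR^{\frac{d+2}2}. \]
In both cases Proposition~\ref{Gain}(i) applies. This proves \eqref{Piece2}. \hfill$\Box$

\section{The level sets of the solution}\label{SecLevel}

Proposition~\ref{OneScale} is a consequence of the following weak-type estimate.

\begin{proposition}\label{Weak}
Let $\delta>0$, and let $u$ be as in \eqref{DefU} with $\|a\|_2=1$. Then
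\[ |\{z\in\T^{d+1}:|u(z)|>2\lambda\}|\lesssim_\delta\lambda^{-p}\qquad\text{for all }\lambda\ge N^\delta. \]
\end{proposition}

\begin{proof}
We may assume that $N$ is large and that $\lambda\le(2N)^{d/2}$. Define $P$ by $\lambda^2=4P^{d/2}$, so that $P\simeq\lambda^{p-2}\lesssim N^2$. Let $F=u\,(1-\lambda/|u|)_+$. Since $\langle F,u\rangle\ge2\lambda^2|\{|u|>2\lambda\}|$, it is enough to prove that $\langle F,u\rangle\lesssim1/P$. From \eqref{Str} and Chebyshev's inequality,
\begin{equation}\label{SizeF}
\|F\|_2^2+\|F\|_{p'}\lesssim N^\eps/P.
\end{equation}

Let $\ell\in(P/2,P]$ be a prime and $G_\ell=(\ell^{-1}\Z/\Z)^{d+1}$. Let $\mathcal B_\ell$ be the average over translations by $G_\ell$, and set
\[ g_\ell=\mathcal B_\ell|u|^2,\qquad\Omega_\ell=\{g_\ell>2\}. \]
Let $\mathcal P_\ell$ be the orthogonal projection onto the frequencies $(k,j)\in\Z^d\times\Z$ with $j\equiv|k|^2\pmod\ell$. It is the convolution with the measure on $G_\ell$ that has mass
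\[ \ell^{-d-1}\sum_{k\bmod\ell}e(k\cdot x+|k|^2t) \]
at $(x,t)$. This mass equals $1/\ell$ at the origin. At the other points it is either zero or, by the evaluation of Gauss sums, of modulus $\ell^{-d/2-1}$.

On each coset $\Gamma$ of $G_\ell$, the operator $\mathcal P_\ell$ acts as an orthogonal projection that fixes $u$. Let $\Gamma$ be disjoint from $\Omega_\ell$, and let $S=\Gamma\cap\{|u|>\lambda\}$. Bounding the norm of $1_S\mathcal P_\ell1_S$ by Schur's test, we get
\[ \sum_S|u|^2\le\big(\ell^{-1}+\ell^{-d/2-1}\#S\big)\sum_\Gamma|u|^2\le\frac1\ell\sum_\Gamma|u|^2+\frac{\lambda^2}2\,\#S . \]
The last term is at most half of the left-hand side. We absorb it and integrate over the cosets, which gives $\langle F,u1_{\Omega_\ell^c}\rangle\le2/\ell$. Since $\Omega_\ell$ is a union of cosets, $\mathcal P_\ell$ fixes $u1_{\Omega_\ell}$. Therefore
\begin{equation}\label{Split}
\langle F,u\rangle\le\frac4P+\|\mathcal P_\ell F\|_2\,\|u\|_{L^2(\Omega_\ell)}.
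\end{equation}

We now take the average $\E$ over the primes $\ell\in(P/2,P]$. There are $\gtrsim P/\log P$ of them, and only $O(\log N)$ divide a given nonzero integer of size $N^{O(1)}$. If $\|\nabla h\|_2\le N^{O(1)}$, the frequencies of $h$ larger than a suitable power $N^C$ contribute at most $N^{-10}$ to $\|h\|_2^2$. Plancherel's theorem then gives
\begin{equation}\label{Primes}
\E\|\mathcal P_\ell h-\mathcal Ph\|_2^2+\E\Big\|\mathcal B_\ell h-\int h\Big\|_2^2\lesssim\frac{N^\eps}P\|h\|_2^2+N^{-10},
\end{equation}
where $\mathcal P$ is the projection onto the frequencies $(k,|k|^2)$ with $|k|\le N^C$. By the dual of \eqref{Str}, $\|\mathcal PF\|_2\lesssim N^\eps\|F\|_{p'}$. As $F$ is a $1$-Lipschitz function of $u$, \eqref{Primes} applies to it, and together with \eqref{SizeF} it yields
\[ \E\|\mathcal P_\ell F\|_2^2\lesssim N^\eps P^{-2}. \]
Next we apply \eqref{Primes} to $h=\min(|u|^2,P^{1/2})$. We have $\|h\|_2^2\le P^{1/2}$ and, by \eqref{Str}, $\||u|^2-h\|_1\lesssim N^\eps P^{-1/d}$. Hence
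\[ \E\|u\|_{L^2(\Omega_\ell)}^2=\E\int_{\Omega_\ell}g_\ell\le2\,\E\|g_\ell-1\|_1\lesssim N^\eps\big(P^{-1/d}+P^{-1/4}\big). \]
By the Cauchy--Schwarz inequality, the last term in \eqref{Split} has average $O(N^\eps P^{-1-\frac1{4d}})$. This is $O(1/P)$ for small $\eps$, because $P\gtrsim N^{4\delta/d}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{OneScale}]
If $W\ge N^{d+1}$, use H\"older's inequality and \eqref{Str}. Otherwise let $\lambda_0=2W^{-1/p}\ge2N^{-d/2+1/p}$. After rescaling, Proposition~\ref{Weak} with $\delta=1/p$ gives $|\{|U|>\lambda\}|\lesssim\lambda^{-p}$ for $\lambda\ge\lambda_0$. Thus $\int|U|^qw\lesssim\lambda_0^qW+\lambda_0^{q-p}\simeq W^{1-q/p}$.
\end{proof}

\section{Decoupling over graphs}\label{SecDec}

For every set $X$ and every $R$-family $v$, H\"older's inequality and \eqref{Dec} give
\begin{equation}\label{Triv}
\|v\|_{L^2(X)}^2\le|X|^\gamma\|v\|_{L^p(X)}^2\lesssim R^\eps|X|^\gamma\|v\|_{p,R}^2 .
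\end{equation}
In this section we improve this by a power of $R$ for graphs of positive dimension.

\begin{proposition}\label{Local}
For every $c>0$ there is $\eta_0\in(0,1)$ such that the following holds. Let $X$ be a graph inside an $R$-cube that meets at most $Mr^{-c}$ cubes of side $r$, for every scale $r\le R$. Then every $R$-family $v$ satisfies
\[ \|v\|_{L^2(X)}^2\lesssim R^{-\eta_0}M^\gamma\|v\|_{p,R}^2 . \]
\end{proposition}

We argue by contradiction. Since $|X|\le M$, if the proposition fails then there is a sequence of $R$, $X$, $M$ and $v\ne0$ with $R\to\infty$ and
\[ \|v\|_{L^2(X)}^2\gtrapprox M^\gamma\|v\|_{p,R}^2. \]
Here and in the rest of the section, $A\lessapprox A'$ means that $A\le R^{o(1)}A'$ along the sequence, and $A\approx A'$ means that $A\lessapprox A'\lessapprox A$. We pass to subsequences when needed.

\subsection{The profile of $X$}
Take $J$ scales $r_i\simeq R^{i/J}$, with $r_J=R$. Classify the $r_1$-cubes according to the dyadic size of the number of $1$-cubes of $X$ that they contain. Within each class, classify the $r_2$-cubes according to the number of $r_1$-cubes of that class, and so on. This splits $X$ into $O(\log R)^J$ parts. Let $J\to\infty$ slowly, and replace $X$ by the part on which $v$ has the largest $L^2$ norm. By the Arzel\`a--Ascoli theorem, there is a nondecreasing, $(d+1)$-Lipschitz function $h$ on $[0,1]$ such that
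\[ |X\cap Q|\approx R^{h(y)}\qquad\text{for every $R^y$-cube $Q$ that meets }X. \]
By \eqref{Triv} we have $|X|\gtrapprox M$, so the hypothesis gives $h(y)\ge cy$. Since $X$ is a graph, $h(y)\le dy$.

Along an infinite set $\mathcal J$ of integers $j$, the functions $2^jh(2^{-j}y)$ converge locally uniformly on $[0,\infty)$ to a function $h_\infty$ with the same properties. There is $y_0>0$ such that
\[ h_\infty'(2y_0)>0\qquad\text{and}\qquad\beta=\frac{h_\infty(2y_0)-h_\infty(y_0)}{y_0}<d+1 . \]
Indeed, the first condition holds for some $y_0$ because $h_\infty$ is not constant. If the second fails, then $h_\infty$ has slope $d+1$ on $[y_0,2y_0]$, and we replace $y_0$ by $2y_0/3$. This cannot go on forever, because $h_\infty(y)\le dy$.

Let $\kappa=c_0/2$, with $c_0$ as in Lemma~\ref{Narrow}. By monotonicity and the first condition, $\beta>0$ and there is $\kappa'\in(0,\kappa/2]$ such that
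\begin{equation}\label{Profile}
h_\infty(2y_0)-h_\infty(y)\ge\kappa'(2y_0-y),\qquad y_0\le y\le2y_0 .
\end{equation}
Let $\eps_0$ be given by Theorem~\ref{HeThm} for $\beta$ and $\kappa'$. We call $j\in\mathcal J$ \emph{good} if $2^jh(2^{-j}y)$ is defined and within $y_0\eps_0/4$ of $h_\infty(y)$ on $[y_0,2y_0]$. There are infinitely many good $j$.

\subsection{Extremal families}
Let $B$ be a $\rho$-cube that meets $X$. We say that a nonzero $\rho$-family $v$ is \emph{extremal on $B$} if
\[ \|v\|_{L^2(X\cap B)}^2\gtrapprox|X\cap B|^\gamma\|v\|_{p,\rho}^2. \]
Our original family is extremal at scale $R$. We will follow the quantity
\[ \rr(v)=\rho^{-1}\|v\|_{2,\rho}^2\big/\|v\|_{p,\rho}^2, \]
which is $\gtrsim1$ by \eqref{Dec}.

Extremality passes to smaller cubes. Let $v$ be extremal on a $\rho'$-cube $B$, with $\|v\|_{p,\rho'}=1$. Let $\rho<\rho'$, and let $b$ range over the $n$ cubes of side $\rho$ that meet $X\cap B$. Put $I_b=|X\cap b|^{-\gamma}\|v\|_{L^2(X\cap b)}^2$. Since $|X\cap B|\approx n|X\cap b|$, extremality, \eqref{Triv}, Minkowski's inequality and \eqref{Dec} give
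\[ \sum_bI_b\gtrapprox n^\gamma,\qquad I_b\lessapprox\|\psi_bv\|_{p,\rho}^2,\qquad\sum_b\|\psi_bv\|_{p,\rho}^p\lesssim\|v\|_{p,\rho}^p\lessapprox1 . \]
By H\"older's inequality, $I_b$ is at least half of its average for $\gtrapprox n$ cubes. We keep the half of them where $\|\psi_bv\|_{p,\rho}$ is smallest, and obtain
\begin{equation}\label{Sub}
I_b\approx\|\psi_bv\|_{p,\rho}^2\approx n^{-2/p}\qquad\text{for $\gtrapprox n$ cubes }b.
\end{equation}
For these cubes $\psi_bv$ is extremal on $b$. Moreover $\rr(\psi_bv)\le R^{C_d}$, because $\|\psi_bv_\tau\|_2\le\|\psi_b\|_{d+2}\|v_\tau\|_p$.

\begin{lemma}\label{Descent}
Fix $j$, and let $\rho\approx R^{2^{-j}y_0}$ be a scale with $\rho^2\le R$. If $v$ is an extremal $\rho^2$-family, there is an extremal $\rho$-family $v'$ with $\rr(v')\lessapprox\rr(v)^{1/2}$. If $j$ is good, then
\[ \rr(v')\lessapprox\rho^{-\frac{\eps_0}{4(d+2)}}\,\rr(v)^{1/2}. \]
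\end{lemma}

This lemma gives the contradiction. Fix $j_0$ with $2^{-j_0}y_0<1$. Given $j_1>j_0$, choose scales $\rho_j\approx R^{2^{-j}y_0}$ with $\rho_{j-1}=\rho_j^2$ for $j_0<j\le j_1$. Starting from \eqref{Sub} at scale $\rho_{j_0}$ and iterating the lemma, we obtain extremal $\rho_j$-families $v^{(j)}$. At $j=j_0$, the ratio $\log\rr(v^{(j)})/\log\rho_j$ is bounded above independently of $j_1$. Up to $o(1)$, this ratio is nonnegative, it never increases with $j$, and it drops by $\frac{\eps_0}{4(d+2)}$ at every good $j$. This is impossible if $j_1$ is large. Thus Proposition~\ref{Local} is reduced to the lemma.

\subsection{Proof of Lemma~\ref{Descent}}
Let $v=\sum_\theta v_\theta$ be extremal on $B$, with $\|v\|_{p,\rho^2}=1$. The caps $\theta$ have side $1/\rho$ and centers $\xi_\theta$, and we keep the letter $\tau$ for caps of side $\rho^{-1/2}$. For each of the $n$ cubes $b$ above, define a measure on the set of caps $\theta$ by
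\[ m_b(\theta)=\rho^{-1}\|\psi_bv_\theta\|_2^2 . \]

\emph{Step 1. Tubes.} For each $\theta$, cover $B$ by the disjoint tubes $T$ on which $t$ lies in the time interval of $B$ and $x+2t\xi_\theta$ lies in a dyadic cube of side $\rho$. Let $\lambda_T$ be the maximum of $m_b(\theta)$ over the cubes $b$ with center in $T$, or zero if there are none. By the Fourier support of $v_\theta$ we have $|v_\theta|^2\lesssim|v_\theta|^2*w_\theta$, where
\[ w_\theta(x,t)=\rho^{-d-2}\big(1+|x+2t\xi_\theta|/\rho+|t|/\rho^2\big)^{-10d}. \]
As $w_\theta$ varies slowly at the scale of $T$, it follows that $\lambda_T\lesssim\rho^d\inf_T|v_\theta|^2*w_\theta$. Since $|T|=\rho^{d+2}$, summing over the tubes associated to $\theta$ gives
\begin{equation}\label{Tubes}
\sum_T\lambda_T\lesssim\rho^{-2}\|v_\theta\|_2^2,\qquad\sum_T\lambda_T^{p/2}\lesssim\|v_\theta\|_p^p .
\end{equation}
In particular, the total mass $|m_b|$ is $O(1)$.

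\emph{Step 2. Removing slabs.} Let $b$ be as in \eqref{Sub}, and let $\zeta>0$. We remove caps $\tau$, together with the caps $\theta\subset\tau$, by the following rule. Suppose that for some dyadic $r\in[\rho^{-1/2},\rho^{-\zeta}]$, the remaining caps $\tau$ that meet some $r$-slab carry more than a fraction $r^\kappa$ of the remaining mass of $m_b$. Then we remove those caps. We stop when there is no such slab, or when the remaining mass is less than $R^{-10d}$.

Each $r$ is used $O(r^{-\kappa}\log R)$ times. By Lemma~\ref{Narrow}, the removed part of $\psi_bv$ has $L^p(X)$ norm $\lessapprox\rho^{-\kappa\zeta}n^{-1/p}$. Let $\zeta\to0$ so slowly that this norm is at most $\frac12I_b^{1/2}$. By \eqref{Triv} and \eqref{Sub}, the remaining family $v_b'$ is extremal on $b$, and $\|v_b'\|_{p,\rho}^2\approx n^{-2/p}$.

Let $m_b'$ be the remaining measure. The Fourier supports of the functions $\psi_bv_\theta$ have bounded overlap, so
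\begin{equation}\label{Ratio}
1\lesssim\rr(v_b')\lessapprox n^{2/p}\,|m_b'| .
\end{equation}
Hence $|m_b'|>R^{-10d}$, and the process stopped for the first reason. Therefore
\begin{equation}\label{NonConc}
m_b'\{\theta:\xi_\theta\in S\}\lessapprox r^{\kappa/2}|m_b'|\qquad\text{for every $r$-slab $S$ with }r\ge1/\rho.
\end{equation}

\emph{Step 3. Pigeonholing.} By \eqref{Ratio}, the tubes with $\lambda_T\le R^{-10d}$ account for a negligible part of each $m_b'$. We classify the other tubes first by the dyadic size $\lambda$ of $\lambda_T$, and then by the dyadic size $K$ of the number of tubes with the same $\theta$ and the same $\lambda$. There are $O(\log^2R)$ classes. Thus there are a class $\mathcal T$, a number $G$ and a set $\mathcal C$ of $\gtrapprox n$ cubes $b$ as in Step 2 such that
\[ |m_b''|\approx|m_b'|\approx G\qquad\text{for all }b\in\mathcal C. \]
Here $m_b''$ is the restriction of $m_b'$ to those $\theta$ whose tube through the center of $b$ belongs to $\mathcal T$. Note that $m_b''(\theta)\lesssim\lambda$, and that $m_b''$ also satisfies \eqref{NonConc}.

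Let $D$ be the number of caps $\theta$ that occur in $\mathcal T$, and put $\omega=G/(\lambda D)\lessapprox1$. Summing \eqref{Tubes} over $\theta$ gives $\lambda DK\lesssim\rr(v)$ and $\lambda DK^{2/p}\lesssim1$. The geometric mean of these bounds is $\lambda DK^{\frac{d+1}{d+2}}\lesssim\rr(v)^{1/2}$. We take $v'=v_b'$ for any $b\in\mathcal C$, and \eqref{Ratio} becomes
\begin{equation}\label{Main}
\rr(v')\lessapprox\omega\,\big(n^{\frac d{d+1}}/K\big)^{\frac{d+1}{d+2}}\,\rr(v)^{1/2}.
\end{equation}

\emph{Step 4. Counting tubes.} The tubes associated to $\theta$ have a unit direction $e_\theta$ parallel to $(-2\xi_\theta,1)$. By \eqref{NonConc}, there is $r\approx1$ such that no $r$-slab carries half of $m_b''$. Choosing each $\xi_{\theta_i}$ at distance at least $r$ from the affine span of the previous ones, we find
\[ \sum_{\theta_0,\dots,\theta_d}|e_{\theta_0}\wedge\dots\wedge e_{\theta_d}|\,m_b''(\theta_0)\cdots m_b''(\theta_d)\gtrapprox G^{d+1}. \]
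Dilate the tubes by a constant and rescale by $1/\rho$. Then \eqref{Kakeya} gives $n(G/\lambda)^{\frac{d+1}d}\lessapprox(DK)^{\frac{d+1}d}$, that is, $n^{\frac d{d+1}}/K\lessapprox1/\omega$. By \eqref{Main},
\[ \rr(v')\lessapprox\omega^{\frac1{d+2}}\,\rr(v)^{1/2}. \]
This proves the first claim of the lemma, and also the second one if $\omega\le\rho^{-\eps_0/4}$.

Finally, let $j$ be good and $\omega>\rho^{-\eps_0/4}$. Let $A$ be the set of centers of the $n$ cubes, rescaled into the unit ball, and let $\delta=1/\rho$. By the definition of a good $j$ and \eqref{Profile},
\[ \rho^{\beta-\eps_0/2}\lessapprox n\lessapprox\rho^{\beta+\eps_0/2},\qquad\#(A\cap B(z,r))\lessapprox\rho^{\eps_0/2}r^{\kappa'}n\quad\text{for }r\ge\delta. \]
Let $m$ be the average of $m_b''/|m_b''|$ over $b\in\mathcal C$, viewed as a measure on the directions $e_\theta$. The condition $|e_\theta\cdot e'|\le r$ confines $\xi_\theta$ to an $O(r)$-slab. So by \eqref{NonConc} the hypotheses of Theorem~\ref{HeThm} hold.

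Let $A_\theta\subset A$ correspond to the cubes $b\in\mathcal C$ with $m_b''(\theta)>0$. Then $m(\theta)\lessapprox\lambda\,\#A_\theta/(Gn)$. Hence the caps with $\#A_\theta\le\rho^{-\eps_0/2}n$ have total mass $\lessapprox\omega^{-1}\rho^{-\eps_0/2}\le\rho^{-\eps_0/4}$, and the conclusion of Theorem~\ref{HeThm} applies to $A'=A_\theta$ and $e=e_\theta$ for some $\theta$. As $A_\theta$ is covered by $O(K)$ tubes of direction $e_\theta$, we get
\[ K\gtrsim\rho^{\frac{d\beta}{d+1}+\eps_0}\gtrapprox\rho^{\eps_0/2}\,n^{\frac d{d+1}}. \]
Inserting this in \eqref{Main} proves the second claim. \hfill$\Box$

\section{Proof of Proposition \ref{Gain}}\label{SecGain}

We first show how to sum local estimates over $\X$ with a loss that depends only on the local scale.

\begin{lemma}\label{Sum}
Let $\rho\le N$ be a scale. To each $\rho$-cube $B$ of $\X$ assign an integer $0\le m_B\le\rho^{d+1}$, and suppose that $m=\sum_Bm_B\le N^d$. Then
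\[ \sum_Bm_B^\gamma\,\|\psi_BU\|_{p,\rho}^2\lesssim\rho^\eps m^\gamma\|a\|_2^2 . \]
\end{lemma}

\begin{proof}
Take $q<p$ close to $p$, and fix a cap $\tau$. Bernstein's inequality gives $\|\psi_BU_\tau\|_p\lesssim\|\psi_BU_\tau\|_q$, and we have $m_B^\gamma\le\rho^\eps m_B^{1-2/q}$. By H\"older's inequality,
\[ \sum_Bm_B^\gamma\|\psi_BU_\tau\|_p^2\lesssim\rho^\eps m^{1-2/q}\Big(\int_{\X}|U_\tau|^qw\Big)^{2/q}, \]
where $w$ is the periodization of $\sum_{m_B\ne0}|\psi_B|^q$. Since $w\lesssim1$ and $\int w\lesssim\rho^{d+1}m$, we conclude by applying Proposition~\ref{OneScale} and summing over $\tau$.
\end{proof}

The next lemma deals with sparse graphs.

\begin{lemma}\label{Sparse}
There is $c_1=c_1(d)>0$ such that the following holds. Let $E\subset\X$ be a graph and $\rho\le N^2$ a scale. Suppose that $\mathcal A(E\cap B)\le A$ for every $\rho$-cube $B$ that meets $E$, and let $W=|E(\rho)|$. If $\|a\|_2\le1$, then
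\[ \int_E|U|^2\lesssim\rho^{-c_1}|E|^\gamma+\frac A\rho\big(N^{-d}W+\rho^{-c_1}W^\gamma\big). \]
\end{lemma}

\begin{proof}
Let $r$ be the dyadic number with $\rho^{-1/4}\le r<2\rho^{-1/4}$, and let $\kappa=c_0/2$. Suppose first that all $k/N$ with $a_k\ne0$ lie in one $r$-slab. We apply H\"older's inequality and Lemma~\ref{Narrow} on each cube of side $r^{-2}\le N$, and we sum by Lemma~\ref{Sum}. This gives $\int_E|U|^2\lesssim r^{c_0}|E|^\gamma\|a\|_2^2$.

In general, we successively remove from $a$ the $r$-slabs on which the remaining coefficients have $\sum|a_k|^2>r^\kappa$. There are at most $r^{-\kappa}$ steps, so the removed part contributes $O(r^{c_0-\kappa}|E|^\gamma)$. We may therefore assume that
\begin{equation}\label{Spread}
\sum_{k/N\in S}|a_k|^2\le r^\kappa\qquad\text{for every $r$-slab }S.
\end{equation}

Let $w=\sum_B|\psi_B|^2$, where the sum is over all the $\rho$-cubes of $\R^{d+1}$ contained in $E(\rho)$. This is a function on $\X$. Indeed, this is clear if $\rho\le N$, and if $\rho>N$ then $w$ is independent of $x$ by Poisson summation. We have $w\lesssim1$ and $\int_{\X}w\lesssim W$, and the spectrum of $w$ lies in $B(0,1/\rho)$. The first estimate in Lemma~\ref{Disp}, applied to each $\psi_BU$, gives
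\[ \int_E|U|^2\lesssim\frac A\rho\int_{\X}|U|^2w . \]
The mean $w_0$ of $w$ contributes $O(N^{-d}W)$ to the last integral. It remains to prove that
\begin{equation}\label{Avg}
\Big|\int_{\X}|U|^2(w-w_0)\Big|\lesssim\rho^{-c_1}W^\gamma .
\end{equation}

Split $U=\sum_\theta U_\theta$ according to caps $\theta$ of side $r$ and center $\xi_\theta$. The product $U_\theta\overline{U_{\theta'}}$ contributes to \eqref{Avg} only if $\theta'$ is equal or adjacent to $\theta$. In that case its nonzero frequencies $(\xi,\zeta)\in\R^d\times\R$ satisfy
\[ \xi\ne0\qquad\text{and}\qquad|\zeta-2\xi_\theta\cdot\xi|\le Cr|\xi| . \]
So in this term we may replace $w-w_0$ by the function $w_\theta$ obtained by applying to $w$ the multiplier $\varphi\big((\zeta-2\xi_\theta\cdot\xi)/(Cr|\xi|)\big)$, defined to be zero for $\xi=0$. Up to a linear change of variables, this multiplier is $\varphi(\zeta/|\xi|)$, which is homogeneous of degree zero and smooth away from the origin. By the Mikhlin theorem and transference \cite[Chapter VII]{SW},
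\begin{equation}\label{Mikhlin}
\|w_\theta\|_q^q\lesssim_qW,\qquad1<q<\infty.
\end{equation}

Write $\|w_\theta\|_2^2=\delta_\theta W$, and let $m_\theta$ be the sum of $|a_k|^2$ over $\theta$ and the adjacent caps. For a fixed $(\xi,\zeta)$, the multiplier vanishes unless $\xi_\theta$ lies in a certain $O(r)$-slab. Plancherel's theorem and \eqref{Spread} therefore give
\begin{equation}\label{Velocity}
\sum_\theta m_\theta\,\delta_\theta\lesssim r^\kappa .
\end{equation}
By \eqref{Mikhlin} and H\"older's inequality, $\|w_\theta\|_q^q\lesssim\delta_\theta^{1/3}W$ for $q=3/2$ and for $q=d+2$. Hence
\[ |\{|w_\theta|>y\}|\lesssim\delta_\theta^{1/3}\,W\min(y^{-3/2},y^{-d-2}). \]
We apply Proposition~\ref{OneScale} with $q=2$ to $U_\theta$ and $U_{\theta'}$ on these sets, recalling that $W\le\rho^{d+1}N^d$. The resulting bounds are integrable in $y$, because $\frac32\gamma<1<(d+2)\gamma$. We obtain
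\[ \int_{\X}|U_\theta U_{\theta'}w_\theta|\lesssim\rho^\eps\,m_\theta\,\delta_\theta^{\gamma/3}\,W^\gamma . \]
Since $\sum m_\theta\lesssim1$, H\"older's inequality and \eqref{Velocity} give $\sum m_\theta\delta_\theta^{\gamma/3}\lesssim r^{\kappa\gamma/3}$. This proves \eqref{Avg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Gain}]
Let $c=\min(c_1,\gamma)/4$, and let $\eta_0$ be given by Proposition~\ref{Local}. For $z\in E$, let $n(z,\rho)$ be the number of $1$-cubes of the periodic set $E$ in the $\rho$-cube that contains $z$.

\emph{The dense part.} Let $E_0$ be the set of $z\in E$ such that $n(z,r)>r^c$ for every scale $r\in[L^{\eta_0},L]$. For an $L$-cube $B$ and a scale $r\le L$, the set $E_0\cap B$ meets at most $L^{c\eta_0}|E\cap B|\,r^{-c}$ cubes of side $r$. By Proposition~\ref{Local} and Lemma~\ref{Sum},
\[ \int_{E_0}|U|^2\lesssim L^{-\eta_0+c\gamma\eta_0}\sum_B|E\cap B|^\gamma\|\psi_BU\|_{p,L}^2\lesssim L^{-\eta_0/2}M^\gamma . \]

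\emph{The sparse part.} For $z\in E\setminus E_0$, let $r(z)$ be the smallest scale $r\in[L^{\eta_0},L]$ with $n(z,r)\le r^c$. Put
\[ n_0(\rho)=\rho^{d/2}\big(\rho^{-c}+(\rho/R)^c\big). \]
Let $\rho(z)$ be the smallest scale $\rho\in[r(z),R)$ with $n(z,\rho)>n_0(\rho)$, and let $\rho(z)=R$ if there is none. Let $E_{r,\rho}$ be the set where $r(z)=r$ and $\rho(z)=\rho$.

An $r$-cube contains at most $r^c$ cubes of $E_{r,\rho}$, and a $\rho'$-cube with $r<\rho'\le\rho$ contains $O(n_0(\rho'))$ of them. Hence, for every $\rho$-cube $B$ that meets $E_{r,\rho}$,
\begin{equation}\label{Schur}
\mathcal A(E_{r,\rho}\cap B)\lesssim r^c+\sum_{\rho'\le R}n_0(\rho')\,(\rho')^{-d/2}\lesssim r^c .
\end{equation}
If $\rho<R$, each such $B$ contains more than $n_0(\rho)$ cubes of $E$, so
\begin{equation}\label{Vol}
|E_{r,\rho}(\rho)|\lesssim M\rho^{\frac{d+2}2}\min(\rho,R/\rho)^c .
\end{equation}
In case (i), this also holds for $\rho=R$ by hypothesis. Whenever \eqref{Vol} holds, Lemma~\ref{Sparse} gives
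\[ \int_{E_{r,\rho}}|U|^2\lesssim\rho^{2c-c_1}M^\gamma+L^cN^{-d}M\rho^{d/2}(R/\rho)^c . \]
The sum of the right-hand side over the scales $L^{\eta_0}\le r\le L$ and $r\le\rho\le R$ is
\[ \lesssim L^{-\eta_0c_1/2}M^\gamma+L^{2c}N^{-d}MR^{d/2}. \]
By \eqref{Room},
\[ N^{-d}MR^{d/2}=M^\gamma\big(MR^{\frac{d+2}2}N^{-d-2}\big)^{\frac d{d+2}}\le L^{-1/2}M^\gamma. \]
As $2c\le1/4$, this proves (i).

In case (ii), only the sets $E_{r,R}$ remain. We use \eqref{Schur} and the second estimate in Lemma~\ref{Disp} on each $R$-cube $B$. We then sum by Lemma~\ref{Sum}, with $m_B$ the number of $R^{1/2}$-cubes that meet $E\cap B$. This gives
\[ \sum_r\int_{E_{r,R}}|U|^2\lesssim L^cR^\eps(M/L)^\gamma\le R^\eps L^{-\gamma/2}M^\gamma, \]
which completes the proof.
\end{proof}

\appendix

\section{}\label{App}

We prove Lemma~\ref{Light} with the major arc decomposition of \cite{B93}. The hypothesis on $\alpha$ means that $\alpha\gamma<1$. Let
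\[ J=N^{\alpha-2+\sigma},\qquad Q=N^{\alpha\gamma-\sigma}, \]
and assume that $N$ is large. We return to $\T^{d+1}$, where the time slices of $E$ have measure at most $JN^{-d}$. Define
\[ K(x,t)=\sum_{k\in\Z^d}\prod_{i=1}^d\varphi\Big(\frac{k_i}N\Big)\,e(k\cdot x+|k|^2t),\qquad\chi(t)=\sum_{q\le Q}\ \sum_{(b,q)=1}\varphi\Big(\frac{N^2(qt-b)}Q\Big), \]
where $b$ ranges over $\Z$. By duality, $\int_E|U|^2\le N^2\sup\langle K*F,F\rangle$, the supremum being taken over all $F$ supported in $E$ with $\|F\|_2=1$. The terms in $\chi$ have disjoint supports, and $0\le\widehat\chi(0)\lesssim Q^2/N^2$, so $\widehat\chi(0)\le1/2$. We write
\[ (1-\widehat\chi(0))K=(\chi-\widehat\chi(0))K+(1-\chi)K . \]

The Ramanujan sum with modulus $q$ at an integer $m\ne0$ is bounded in absolute value by $(q,m)$. By the divisor bound and the decay of $\widehat\varphi$,
\[ |\widehat\chi(m)|\le\sum_{q\le Q}\frac{Q\,(q,m)}{qN^2}\,\Big|\widehat\varphi\Big(\frac{mQ}{qN^2}\Big)\Big|\lesssim N^{\eps-2}Q,\qquad m\ne0. \]
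This bounds the Fourier coefficients of $(\chi-\widehat\chi(0))K$, and hence its contribution to $\langle K*F,F\rangle$.

By Dirichlet's theorem, for every $t$ there are coprime $b$ and $q\ge1$ such that $Y=\max(q,N^2|qt-b|)\le N$. Weyl's bound in the form of \cite[Lemma 3.18]{B93} gives $|K(x,t)|\lesssim N^dY^{-d/2}$. If $Y\le Q$, then $\chi(t)=1$. Moreover, the set of $t$ with $Y\le Y_0$ has measure $O(Y_0^2/N^2)$. Summing over the dyadic values of $Y\in[Q,N]$, we get
\[ \|(1-\chi)K\|_{L^1_tL^\infty_x}\lesssim N^{d-2+\eps}\big(Q^{2-d/2}+N^{2-d/2}\big). \]
Since $\|F\|_{L^2_tL^1_x}^2\le JN^{-d}$, Young's inequality bounds the contribution of $(1-\chi)K$, and altogether
\[ \int_E|U|^2\lesssim N^\eps\big(Q+JQ^{2-d/2}+JN^{2-d/2}\big). \]
Finally,
\[ JQ^{2-d/2}=N^{\alpha\gamma-2(1-\alpha\gamma)+O(\sigma)},\qquad JN^{2-d/2}=N^{\alpha\gamma-\frac d2(1-\alpha\gamma)+\sigma}. \]
Both are at most $Q$ if $\sigma$ is small, and the lemma follows. \hfill$\Box$

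\end{document}
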